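\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\MM}{\mathbb M}
\newcommand{\NN}{\mathbb N}
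\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Puk}{\operatorname{Puk}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\vp}{\varepsilon}
\newcommand{\vt}{\mathbin{\overline\otimes}}

\title{Simple masas in McDuff factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L10, 46L36}

\begin{document}

\begin{abstract}
We prove that every separable McDuff factor of type $\mathrm{II}_1$ contains a strongly singular masa whose left and right actions generate a maximal abelian algebra on the standard Hilbert space. Together with a theorem of White, this shows that every nonempty subset of $\NN\cup\{\infty\}$ occurs as a Puk\'anszky invariant in every such factor. We also prove that these factors are tight in the sense of Popa. The results apply in particular to the tensor product of a free group factor with the hyperfinite factor, which has no Cartan masa.
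\end{abstract}

\maketitle

\section{Introduction}

Let $\cM$ be a separable type $\mathrm{II}_1$ factor, acting on $L^2(\cM)$ with canonical conjugation $J$. The left and right actions of a maximal abelian self-adjoint subalgebra (masa) $\cA\subseteq\cM$ generate an abelian von Neumann algebra
\begin{equation}
\cZ_{\cA}=(\cA\cup J\cA J)''\subseteq B(L^2(\cM)).
\end{equation}
The masa is called \emph{simple}, or an \emph{s-masa}, if $\cZ_\cA$ is maximal abelian in $B(L^2(\cM))$. More generally, its Puk\'anszky invariant $\Puk(\cA)$, introduced in \cite{Puk}, is the set of those $n\in\NN\cup\{\infty\}$ for which the commutant of $\cZ_\cA$ on $L^2(\cM)\ominus L^2(\cA)$ has a nonzero summand of type $\mathrm I_n$. Thus $\cA$ is simple precisely when $\Puk(\cA)=\{1\}$. Cartan masas are simple, \cite{PopaCartan}. The question of whether every factor has a simple masa goes back to Ambrose and Singer, and it was answered by free entropy: the free group factors have none, \cite{Voi,Ge,Dyk}.

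Free entropy gives no obstruction when $\cM$ is a \emph{McDuff factor}, meaning that $\cM\cong\cM\vt\cR$ where $\cR$ is the hyperfinite type $\mathrm{II}_1$ factor. Following work on $\cR$ in \cite{NS,DSS}, White proved in \cite{White} that every subset of $\NN\cup\{\infty\}$ containing $\infty$ is a Puk\'anszky invariant in every separable McDuff factor. He obtained all nonempty subsets under the additional hypothesis that the factor has a simple masa. This left open whether the hypothesis always holds. Cartan masas cannot settle the matter, because $VN(\FF_2)\vt\cR$ has none, \cite{OP}. Popa later gave a local characterization of the factors which have a simple masa, \cite{PopaMasa}, and Krogager and Vaes constructed the first examples with a simple masa and no Cartan masa, \cite{KV}. To our knowledge the problem has remained open even for $VN(\FF_2)\vt\cR$. Our main result, Theorem~\ref{main}, is that \emph{every separable McDuff factor has a simple masa}, and that this masa may be taken to be strongly singular.

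One of our tools is the criterion for strong singularity of Robertson, Sinclair and Smith, \cite{RSS}. For each finite set it asks for one unitary $v\in\cA$ which, placed between any two members $x,y$ of the set, makes the conditional expectation almost multiplicative:
\begin{equation}\label{wahp}
\|\EE_\cA(xvy)-\EE_\cA(x)v\EE_\cA(y)\|_2<\vp .
\end{equation}
We use this as it stands to obtain singularity. To control multiplicity we use a similar condition with the trace in place of $\EE_\cA$, at every position of a long word. For a suitable unitary $z$, the products $x_1zx_2z\cdots zx_n$ behave in $L^2$ like the tensors $x_1\otimes\cdots\otimes x_n$. Left and right multiplication can then insert a given element at a random position in a random word, after which the word carries almost no information about that element. If the random choices are indexed by a matrix algebra in $\cR$, the information passes to this matrix algebra, and the problem becomes finite dimensional.

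The paper is organized as follows. Section~2 collects the criteria for singularity and simplicity, and produces the unitaries that we need. Section~3 contains the reduction to finite dimensions (Proposition~\ref{transfer}), which is the main new step. In Section~4 we solve the finite dimensional problem, and deduce that orthogonal elements of any separable type $\mathrm{II}_1$ factor become matrices with almost disjoint supports after amplification and multiplication by two unitaries (Theorem~\ref{disjoint}). These two sections borrow from quantum information theory. The estimate in Section~3 is a form of the convex split lemma of \cite{ADJ}, and the construction in Section~4 is a matrix version of Vaidman's measurement scheme, \cite{Vaid}. We prove both in the form required. In Section~5 we build the masa by Popa's iterative method, \cite{PopaSing,PopaMasa}. In the last section we show that every separable McDuff factor is \emph{tight}: it contains hyperfinite subfactors $\cR_0,\cR_1$ such that
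\begin{equation}\label{tightdef}
(\cR_0\cup J\cR_1J)''=B(L^2(\cM)).
\end{equation}
This is the McDuff case of the conjecture formulated by Popa in \cite{PopaTight}.

Our argument needs matrix algebras which almost commute with a given finite set. We do not know whether the conclusions hold for all factors with property $\Gamma$, or for $VN(\FF_2)\vt VN(\FF_2)$.

\section{Singularity and multiplicity}

Throughout, a separable factor is one with separable predual. We write $\tr$ for normalized traces, including the one on the $k\times k$ matrices $\MM_k$, and $\|\cdot\|_2$ for the associated norm. For operators between finite dimensional Hilbert spaces, $\|\cdot\|_1$ and $\|\cdot\|_{\HS}$ denote the trace norm and the Hilbert--Schmidt norm defined by the unnormalized trace $\Tr$. Inner products are linear in the first variable, and $[X]$ is the closed linear span of a set $X$ of vectors. We call a finite dimensional abelian unital $*$-subalgebra \emph{balanced} if its minimal projections all have the same trace.

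Recall from \cite{SS,RSS} that a von Neumann subalgebra $\cA\subseteq\cM$ is \emph{strongly singular} if
\begin{equation}\label{ss}
\sup_{\|x\|\le1}\|\EE_\cA(x)-\EE_{u\cA u^*}(x)\|_2\ge\|u-\EE_\cA(u)\|_2
\end{equation}
for every unitary $u\in\cM$. Such an algebra contains every unitary which normalizes it. In particular, if it is abelian then it is a singular masa.

\begin{lemma}[{\cite[Lemma 2.1]{RSS}}]\label{rss}
Let $\cA$ be a von Neumann subalgebra of a type $\mathrm{II}_1$ factor $\cM$. If for every finite set $F\subseteq\cM$ and every $\vp>0$ some unitary $v\in\cA$ satisfies \eqref{wahp} for all $x,y\in F$, then $\cA$ is strongly singular.
\end{lemma}

The unitaries which we insert between elements come from a theorem of Popa, \cite{PopaFree}: if $\cN$ is a separable type $\mathrm{II}_1$ factor and $\omega$ is a free ultrafilter on $\NN$, then the ultrapower $\cN^\omega$ contains a Haar unitary which is free from $\cN$. We need two consequences.

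\begin{lemma}\label{free}
Let $\cN$ be a separable type $\mathrm{II}_1$ factor.
\begin{enumerate}
\item[(i)] Let $E\subseteq\cN$ be a finite dimensional subspace, with the inner product of $L^2(\cN)$, and let $n\ge1$. There is a unitary $z\in\cN$ for which the linear map
\begin{equation}\label{mu}
\mu\colon E^{\otimes n}\to L^2(\cN),\qquad \mu(x_1\otimes\cdots\otimes x_n)=x_1zx_2z\cdots zx_n,
\end{equation}
has norm at most $2$ on the Hilbert space tensor product.
\item[(ii)] Let $F\subseteq\cN$ be a finite set of contractions, and let $r\ge1$ and $q\ge2$. There are balanced subalgebras $\cD_1,\dots,\cD_r\subseteq\cN$ of dimension $q$, and unitaries $v_b\in\cD_b$, such that
\begin{equation}\label{cross}
\sum_{f}\|fxv_byf\|_2^2<2/q\qquad(x,y\in F,\ a\ne b),
\end{equation}
where $f$ runs over the minimal projections of $\cD_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in\cN^\omega$ be a Haar unitary free from $\cN$. The algebras $z^j\cN z^{-j}$, $j\in\mathbb Z$, are then free. We compute with this $z$. Since it is represented by a sequence of unitaries in $\cN$, and each assertion involves only finitely many traces, a suitable term of that sequence will give the result.

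(i) Put $a_j=z^{j-1}x_jz^{1-j}$, so that $x_1zx_2\cdots zx_n=a_1\cdots a_nz^{n-1}$. Define $b_j$ from $y_j\in E$ in the same way. As $b_1^*a_1$ is free from the remaining terms, induction gives
\[
\tr(b_n^*\cdots b_1^*a_1\cdots a_n)=\prod_{j=1}^n\tr(y_j^*x_j).
\]
Thus \eqref{mu} defines an isometry into $L^2(\cN^\omega)$.

(ii) Take a balanced $\cD\subseteq\cN$ of dimension $q$ and a unitary $v_0\in\cD$ of trace zero. Put $\cD_a=z^a\cD z^{-a}$ and $v_b=z^bv_0z^{-b}$. When $a\ne b$, the unitary $v_b$ has trace zero and is free from the algebra generated by $\cN$ and $\cD_a$. Hence
\[
\|fxv_byf\|_2^2=\tr\bigl((x^*fx)v_b(yfy^*)v_b^*\bigr)=\tr(x^*fx)\tr(yfy^*)\le q^{-2},
\]
and the sum in \eqref{cross} is at most $1/q$.
\end{proof}

We turn to multiplicity. The following test is standard in spectral theory.

\begin{lemma}\label{cyclic}
Let $\cZ$ be an abelian von Neumann algebra on a Hilbert space $H$. Suppose that, for all $\xi_1,\xi_2$ in a dense subset of $H$ and all $\vp>0$, there is $\eta\in H$ with $\dist(\xi_i,[\cZ\eta])<\vp$ for $i=1,2$. Then $\cZ$ is maximal abelian in $B(H)$.
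\end{lemma}

\begin{proof}
By density the hypothesis holds for all pairs of vectors. If $\cZ$ is not maximal abelian then $\cZ'$ is not abelian, so it contains a nonzero partial isometry $w$ with orthogonal initial and final spaces. Take a unit vector $\xi_1$ in the initial space, and let $\xi_2=w\xi_1$. We may identify $H_0=[\cZ\xi_1]\oplus[\cZ\xi_2]$ with $L^2(X,\nu;\CC^2)$ for a probability space $(X,\nu)$, in such a way that $\cZ$ acts by scalar functions and $\xi_1,\xi_2$ are the constant basis vectors.

The projection onto $H_0$ commutes with $\cZ$. For any $\eta$, it therefore maps $[\cZ\eta]$ into the sections of a field of subspaces of $\CC^2$ of dimension at most one. The squared distances from the two basis vectors to such a subspace have sum at least $1$. Integration gives $\sum_i\dist(\xi_i,[\cZ\eta])^2\ge1$, a contradiction.
\end{proof}

It suffices to apply this test to off-diagonal corners. This will allow us to choose the left and right actions independently.

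\begin{lemma}\label{corners}
Let $\cA\subseteq\cM$ be a masa, generated by a set $P$ of projections which is closed under $p\mapsto1-p$. If the restriction of $\cZ_\cA$ to $pL^2(\cM)(1-p)$ is maximal abelian for each $p\in P$, then $\cA$ is simple.
\end{lemma}

\begin{proof}
The projections $pJ(1-p)J$, $p\in P$, belong to $\cZ_\cA$. A vector is annihilated by all of them precisely when it commutes with $P$, that is, when it lies in $L^2(\cA'\cap\cM)=L^2(\cA)$. Together with the projection onto $L^2(\cA)$, they therefore form a family of central projections of $\cZ_\cA'$ with supremum $1$. The reduction of $\cZ_\cA'$ by each member of this family is abelian. So $\cZ_\cA'$ is abelian, and equals $\cZ_\cA$.
\end{proof}

\section{Averaging over words}

Let $E$ be a finite dimensional subspace of a factor $\cN$, regarded as a subspace of $L^2(\cN)$. We identify $L^2(\cN\otimes\MM_k)$ with $L^2(\cN)\otimes L^2(\MM_k)$. The vectors $x\otimes1$, $x\in E$, differ only in the first tensor factor. We now multiply them on the left and right by unitaries so that, up to a small error, they differ only in the second.

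\begin{proposition}\label{transfer}
Let $\cN$ be a separable type $\mathrm{II}_1$ factor, let $E\subseteq\cN$ be a finite dimensional subspace, and let $\vp>0$. There are an integer $k\ge2$, unitaries $U,V\in\cN\otimes\MM_k$, a linear map $\Lambda\colon E\to L^2(\cN)\otimes L^2(\MM_k)$ and a $*$-homomorphism $\pi\colon B(E)\to B(L^2(\MM_k))$, not necessarily unital, such that
\begin{align}
\|U(x\otimes1)V-\Lambda x\|_2&\le\vp\|x\|_2,\label{t1}\\
(1\otimes\pi(t))\Lambda x&=\Lambda tx\label{t2}
\end{align}
for all $x\in E$ and $t\in B(E)$.
\end{proposition}

\begin{proof}
The conclusion passes to subspaces, so we may assume that $E$ is spanned by unitaries $w_1,\dots,w_K$. Let $x_1,\dots,x_d$ be an orthonormal basis of $E$, so that $d\le K$. Write $\theta_{x,y}$ for the rank one operator $\zeta\mapsto\langle\zeta,y\rangle x$. The positive operator
\[
\sigma=\frac1K\sum_{g=1}^K\theta_{w_g,w_g}\in B(E)
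\]
is invertible, and $\Tr(\sigma)=1$. Put
\begin{equation}
c_{jl}=\theta_{x_j,x_l}-\delta_{jl}\sigma,\qquad \kappa=\sum_{j,l=1}^d\|\sigma^{-1/2}c_{jl}\|_{\HS},
\end{equation}
and note that $\Tr(c_{jl})=0$. Choose $n\ge\max(d,2)$ with $\kappa n^{-1/2}\le\vp^2/4$. Then choose $z$ and $\mu$ by Lemma~\ref{free}~(i).

Let $I=\{1,\dots,n\}\times\{1,\dots,K\}^n$ and $k=|I|$. Give $I$ the uniform probability measure, and identify $L^2(I)$ with the diagonal matrices in $L^2(\MM_k)$. We regard vectors in $E^{\otimes n}\otimes L^2(I)$ as functions on $I$. Define $S\colon E\to E^{\otimes n}\otimes L^2(I)$ by
\begin{equation}
(Sx)(\alpha)=w_{g_1}\otimes\cdots\otimes w_{g_{i-1}}\otimes x\otimes w_{g_{i+1}}\otimes\cdots\otimes w_{g_n},\qquad \alpha=(i,g)\in I.
\end{equation}
For the same $\alpha$, define unitaries
\[
U_\alpha=(w_{g_1}z)\cdots(w_{g_{i-1}}z),\qquad V_\alpha=(zw_{g_{i+1}})\cdots(zw_{g_n}),
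\]
with empty products equal to $1$. Let $U,V\in\cN\otimes\MM_k$ be the diagonal matrices with these entries. Since $\mu((Sx)(\alpha))=U_\alpha xV_\alpha$, we have
\begin{equation}\label{UV}
U(x\otimes1)V=(\mu\otimes1)Sx,\qquad x\in E.
\end{equation}
It remains to approximate $S$, which is a finite dimensional problem.

For $\xi\in E^{\otimes n}\otimes L^2(I)$, let $T(\xi)\colon\CC^I\to E^{\otimes n}$ be the operator whose $\alpha$-th column is $k^{-1/2}\xi(\alpha)$. The map $\xi\mapsto T(\xi)$ is a linear bijection, and
\begin{equation}\label{transpose}
\|T(\xi)\|_{\HS}=\|\xi\|,\qquad T((1\otimes c)\xi)=T(\xi)c^{\mathrm t}
\end{equation}
for every $I\times I$ matrix $c$ acting on $L^2(I)$, where $c^{\mathrm t}$ is the transpose. Put $T_j=T(Sx_j)$ and $\rho=\sigma^{\otimes n}$. Averaging over the letters $g_1,\dots,g_n$ gives
\begin{equation}\label{split}
T_jT_l^*-\delta_{jl}\rho=\frac1n\sum_{i=1}^n\sigma^{\otimes(i-1)}\otimes c_{jl}\otimes\sigma^{\otimes(n-i)}.
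\end{equation}
Multiply the $i$-th summand on the left by $\rho^{-1/2}$. The result has $\sigma^{-1/2}c_{jl}$ in position $i$ and $\sigma^{1/2}$ in every other position. Now $\|\sigma^{1/2}\|_{\HS}=1$, and $\sigma^{1/2}$ is orthogonal to $\sigma^{-1/2}c_{jl}$ because $\Tr(c_{jl})=0$. These $n$ operators are therefore pairwise orthogonal for the Hilbert--Schmidt inner product, and H\"older's inequality gives
\begin{equation}\label{split2}
\|T_jT_l^*-\delta_{jl}\rho\|_1\le\|\rho^{1/2}\|_{\HS}\,\|\rho^{-1/2}(T_jT_l^*-\delta_{jl}\rho)\|_{\HS}=n^{-1/2}\|\sigma^{-1/2}c_{jl}\|_{\HS}.
\end{equation}

Let $T\colon\CC^I\to(E^{\otimes n})^{\oplus d}$ be the column with entries $T_1,\dots,T_d$. Summing \eqref{split2} over $j$ and $l$, we obtain
\begin{equation}
\|TT^*-\rho^{\oplus d}\|_1\le\kappa n^{-1/2}\le\vp^2/4.
\end{equation}
The domain of $T$ has dimension $nK^n\ge d^{n+1}$. The partial isometry in the polar decomposition of $T$ can therefore be extended to a coisometry, and so $T=(TT^*)^{1/2}W$ with $WW^*=1$. The entries $W_1,\dots,W_d$ of the column $W$ satisfy $W_jW_l^*=\delta_{jl}1$. The Powers--St\o rmer inequality, \cite{PS}, states that $\|a^{1/2}-b^{1/2}\|_{\HS}^2\le\|a-b\|_1$ for positive $a$ and $b$. Hence
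\begin{equation}\label{ps}
\sum_{j=1}^d\|T_j-\rho^{1/2}W_j\|_{\HS}^2=\|(TT^*)^{1/2}-(\rho^{\oplus d})^{1/2}\|_{\HS}^2\le\vp^2/4.
\end{equation}

Define a linear map $S_0\colon E\to E^{\otimes n}\otimes L^2(I)$ by $T(S_0x_j)=\rho^{1/2}W_j$. Then $\|S-S_0\|\le\vp/2$, by \eqref{ps}. The relations $W_jW_l^*=\delta_{jl}1$ show that
\[
\pi(\theta_{x_j,x_l})=(W_l^*W_j)^{\mathrm t}
\]
defines a $*$-homomorphism from $B(E)$ into $B(L^2(I))$. By \eqref{transpose},
\[
T\bigl((1\otimes\pi(\theta_{x_j,x_l}))S_0x_s\bigr)=\rho^{1/2}W_sW_l^*W_j=\delta_{sl}T(S_0x_j).
\]
Thus $(1\otimes\pi(t))S_0=S_0t$ for all $t\in B(E)$. Extend each $\pi(t)$ by zero on the off-diagonal matrices, and put $\Lambda=(\mu\otimes1)S_0$. Then \eqref{t2} holds, and \eqref{t1} follows from \eqref{UV} and $\|\mu\|\le2$.
\end{proof}

\begin{remark}
Inequality \eqref{split2} is a version of the convex split lemma of Anshu, Devabathini and Jain, \cite{ADJ}. Passing from it to $S_0$ is the usual application of Uhlmann's theorem, \cite{Uhl}. What brings these facts to bear on an arbitrary factor is \eqref{UV}: inserting $x$ at any position of a word requires only one multiplication on the left and one on the right.
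\end{remark}

\section{Matrices with disjoint supports}

Proposition~\ref{transfer} associates orthogonal subspaces of $L^2(\MM_k)$ to orthogonal elements of $\cN$. In this section we separate those subspaces by abelian algebras acting on the left and right. The method is Vaidman's repeated use, \cite{Vaid}, of the teleportation identity of \cite{Tel}.

Let $e_1,\dots,e_d$ be the standard basis of $\CC^d$. Let $\cW_d$ be the set of the $d^2$ unitaries $X^aZ^b$, $0\le a,b<d$, where $X$ is the cyclic shift and $Z$ is the diagonal matrix of $d$-th roots of unity. This set contains $1$ and is an orthonormal basis of $L^2(\MM_d)$. Each of its members has exactly one nonzero entry in every row. Put
\[
\beta_d=d^{-1/2}\sum_{i=1}^de_i\otimes e_i .
\]
The maps $y\mapsto(y\otimes1)\beta_d$ and $y\mapsto(1\otimes y)\beta_d$ are unitaries from $L^2(\MM_d)$ onto $\CC^d\otimes\CC^d$. Expanding in the standard basis gives
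\begin{equation}\label{tele}
\bigl\langle\psi\otimes(1\otimes y)\beta_d,\ (w^*\otimes1)\beta_d\otimes\phi\bigr\rangle=d^{-1}\langle yw\psi,\phi\rangle
\end{equation}
for $y,w\in\MM_d$ and $\psi,\phi\in\CC^d$.

\begin{lemma}\label{program}
Let $d\ge2$ and $r\ge0$. There are a finite dimensional Hilbert space $H$, an orthonormal basis $\cU$ of $\CC^d\otimes H$, and a subset $\cU_0\subseteq\cU$ satisfying
\begin{equation}\label{bad}
|\cU\setminus\cU_0|=(1-d^{-2})^r|\cU|,
\end{equation}
with the following property. For each unitary $T\in\MM_d$ there is an orthonormal basis $\cV(T)$ of $H$ such that, whenever $u\in\cU_0$ and $v\in\cV(T)$, at most one of the numbers
\[
\langle Te_j\otimes v,u\rangle,\qquad1\le j\le d,
\]
is nonzero.
\end{lemma}

\begin{proof}
For $r=0$, take $H=\CC$, any basis $\cU$, and $\cU_0=\emptyset$. Suppose that $H$, $\cU$, $\cU_0$ and the bases $\cV(T)$ have been found for some $r$. Take a copy $H_w$ of $H$ for each $w\in\cW_d$, and put
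\[
L=\bigotimes_{w\in\cW_d}H_w,\qquad \widetilde H=\CC^d\otimes\CC^d\otimes L.
\]

For each $w\in\cW_d$ we choose an orthonormal basis $Y_w$ of $\CC^d\otimes L$. The basis $Y_1$ consists of the vectors $e_i\otimes b$, where $b$ runs over an orthonormal basis of $L$. For $w\ne1$, the basis $Y_w$ consists of the vectors $u\otimes b$, where $u\in\cU$ is placed in $\CC^d\otimes H_w$ and $b$ runs over an orthonormal basis of $\bigotimes_{w'\ne w}H_{w'}$. The vectors
\begin{equation}\label{newu}
\tilde u=(w^*\otimes1)\beta_d\otimes\zeta,\qquad w\in\cW_d,\quad \zeta\in Y_w,
\end{equation}
form an orthonormal basis $\widetilde\cU$ of $\CC^d\otimes\widetilde H=(\CC^d\otimes\CC^d)\otimes(\CC^d\otimes L)$. Let $\widetilde\cU_0$ consist of those for which either $w=1$, or $w\ne1$ and $\zeta=u\otimes b$ with $u\in\cU_0$. Then \eqref{bad} holds with $r+1$ in place of $r$.

Given a unitary $T$, let $\widetilde\cV(T)$ consist of the vectors
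\begin{equation}\label{newv}
\tilde v=(1\otimes sT^*)\beta_d\otimes\bigotimes_{w'\in\cW_d}v_{w'},\qquad s\in\cW_d,\quad v_{w'}\in\cV(sT^*w'T).
\end{equation}
The first factors form an orthonormal basis of $\CC^d\otimes\CC^d$, and for each $s$ the second factors form one of $L$. So $\widetilde\cV(T)$ is an orthonormal basis of $\widetilde H$. For the vectors \eqref{newu} and \eqref{newv}, identity \eqref{tele} gives
\[
\langle Te_j\otimes\tilde v,\tilde u\rangle=d^{-1}\Bigl\langle (sT^*wT)e_j\otimes\bigotimes_{w'}v_{w'},\ \zeta\Bigr\rangle .
\]
If $w=1$ and $\zeta=e_i\otimes b$, this is $\langle se_j,e_i\rangle$ multiplied by a number independent of $j$. If $w\ne1$ and $\zeta=u\otimes b$ with $u\in\cU_0$, it is $\langle(sT^*wT)e_j\otimes v_w,u\rangle$ multiplied by a number independent of $j$. In either case it is nonzero for at most one $j$, which completes the induction.
\end{proof}

The \emph{support} of a matrix, with scalar entries or with entries in $L^2(\cN)$, is the set of positions of its nonzero entries.

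\begin{lemma}\label{matrix}
Let $k\ge2$, let $y_1,\dots,y_{k^2}$ be an orthonormal basis of $L^2(\MM_k)$, and let $\delta>0$. There are an integer $m$, unitaries $U,V\in\MM_k\otimes\MM_m=\MM_{km}$, and a linear contraction $\Theta_0\colon L^2(\MM_k)\to L^2(\MM_{km})$ such that the matrices $\Theta_0y_j$ have pairwise disjoint supports and
\begin{equation}
\|U(y\otimes1)V-\Theta_0y\|_2\le\delta\|y\|_2,\qquad y\in\MM_k.
\end{equation}
\end{lemma}

\begin{proof}
Put $d=k^2$ and identify $\CC^d$ with $\CC^k\otimes\CC^k$. Apply Lemma~\ref{program}, with $r$ so large that $d(1-d^{-2})^r\le\delta^2$. Let $\CC^m=\CC^k\otimes H$, so that $\CC^k\otimes\CC^m=\CC^d\otimes H$ and $|\cU|=km$. For each $w\in\cW_k$, the formula $T_we_j=(y_j\otimes w)\beta_k$ defines a unitary $T_w\in\MM_d$. The vectors
\begin{equation}\label{columns}
(1\otimes w)\beta_k\otimes v,\qquad w\in\cW_k,\quad v\in\cV(T_w),
\end{equation}
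form an orthonormal basis of $\CC^d\otimes H$, and $y_j\otimes1$ maps the vector \eqref{columns} to $T_we_j\otimes v$.

Choose $U$ and $V$ so that $U(y\otimes1)V$ is the matrix of $y\otimes1$ with respect to the basis \eqref{columns} in the domain and the basis $\cU$ in the range. The entries of $U(y_j\otimes1)V$ are then the numbers $\langle T_we_j\otimes v,u\rangle$. Obtain $\Theta_0y$ from $U(y\otimes1)V$ by replacing the rows indexed by $\cU\setminus\cU_0$ with zeros. This defines a contraction, and the supports of the $\Theta_0y_j$ are disjoint by Lemma~\ref{program}. For fixed $w$, the vectors $T_we_j\otimes v$ form an orthonormal basis. Therefore
\[
\sum_j\|U(y_j\otimes1)V-\Theta_0y_j\|_2^2=\frac1{km}\sum_{u\notin\cU_0}\sum_{w\in\cW_k}\sum_{j,v}|\langle T_we_j\otimes v,u\rangle|^2=d(1-d^{-2})^r\le\delta^2.
\]
The result follows, since the Hilbert--Schmidt norm dominates the operator norm.
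\end{proof}

We can now combine the two steps.

\begin{theorem}\label{disjoint}
Let $\cN$ be a separable type $\mathrm{II}_1$ factor, let $x_1,\dots,x_d\in\cN$ be orthonormal in $L^2(\cN)$, and let $\vp>0$. There are an integer $l$, unitaries $U,V\in\cN\otimes\MM_l$, and $l\times l$ matrices $\xi_1,\dots,\xi_d$ over $L^2(\cN)$ with pairwise disjoint supports, such that
\begin{equation}
\|U(x_i\otimes1)V-\xi_i\|_2\le\vp,\qquad1\le i\le d.
\end{equation}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{transfer} to the span of the $x_i$, with $\vp/2$ in place of $\vp$. This gives $k$, $\Lambda$, $\pi$ and unitaries $U_1,V_1$. The ranges $H_i$ of the projections $\pi(\theta_{x_i,x_i})$ are pairwise orthogonal subspaces of $L^2(\MM_k)$, and $\Lambda x_i\in L^2(\cN)\otimes H_i$ by \eqref{t2}. Choose an orthonormal basis $(y_j)$ of $L^2(\MM_k)$ which contains a basis of each $H_i$. Lemma~\ref{matrix}, with $\delta=\vp/2$, gives $m$, $\Theta_0$ and unitaries $U_2,V_2$. Put $l=km$ and
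\[
U=(1\otimes U_2)(U_1\otimes1),\qquad V=(V_1\otimes1)(1\otimes V_2),\qquad \xi_i=(1\otimes\Theta_0)\Lambda x_i .
\]
The support of $\xi_i$ lies in the union of the supports of those $\Theta_0y_j$ for which $y_j\in H_i$. So the supports of the $\xi_i$ are disjoint. Writing $\Theta y=U_2(y\otimes1)V_2$, we have
\[
U(x_i\otimes1)V-\xi_i=\bigl(1\otimes(\Theta-\Theta_0)\bigr)\bigl(U_1(x_i\otimes1)V_1\bigr)+(1\otimes\Theta_0)\bigl(U_1(x_i\otimes1)V_1-\Lambda x_i\bigr),
\]
and each term on the right has norm at most $\vp/2$.
\end{proof}

In a McDuff factor the amplification can be carried out internally. Indeed, $\cR$ is an infinite tensor product of matrix algebras. So, given a separable McDuff factor $\cN$ and a finite subset of $L^2(\cN)$, we can write
\begin{equation}\label{mcduff}
\cN=\cN_0\vt\cR
\end{equation}
where $\cN_0$ is a type $\mathrm{II}_1$ factor and the given vectors are as close as we wish to $\cN_0\otimes1$. Moreover, $\cR$ contains a unital copy of every $\MM_l$.

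\begin{corollary}\label{local}
Let $\cN$ be a separable McDuff factor, let $F\subseteq\cN$ be finite, and let $\vp>0$. There are balanced subalgebras $\cB,\cC\subseteq\cN$ of the same dimension, and a vector $\eta\in L^2(\cN)$, such that
\[
\dist(x,[\cB\eta\cC])<\vp,\qquad x\in F.
\]
\end{corollary}

\begin{proof}
By \eqref{mcduff} we may assume that $F\subseteq\cN_0$. Passing to a basis of its span and decreasing $\vp$, we may also assume that $F=\{x_1,\dots,x_d\}$ is orthonormal. Apply Theorem~\ref{disjoint} to $\cN_0$, with $\vp/2$ in place of $\vp$, and regard $\cN_0\otimes\MM_l$ as a subfactor of $\cN$. Let $\cD$ be the algebra of diagonal matrices in $1\otimes\MM_l$, and let $\xi=\sum_i\xi_i$. Since the supports are disjoint, each $\xi_i$ belongs to $[\cD\xi\cD]$. We may thus take $\cB=U^*\cD U$, $\cC=V\cD V^*$ and $\eta=U^*\xi V^*$.
\end{proof}

\section{Simple masas}

In this section $\cM$ is a separable McDuff factor. The masa will be generated by an increasing sequence of balanced subalgebras. If $\cA_0\subseteq\cM$ is balanced and has dimension $r$, we can write
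\begin{equation}\label{blocks}
\cM=\MM_r\otimes\cN,
\end{equation}
with matrix units $(e_{ab})$ for $\MM_r$ such that the $e_{aa}$ are the minimal projections of $\cA_0$. The factor $\cN$ is isomorphic to a corner of $\cM$, and so it is again McDuff. We denote the entries of $x\in\cM$ by $x_{ab}\in\cN$. Any balanced subalgebras $\cD_1,\dots,\cD_r\subseteq\cN$ of a common dimension define a balanced algebra
\begin{equation}\label{refine}
\cA_1=\bigoplus_{a=1}^re_{aa}\otimes\cD_a\supseteq\cA_0 .
\end{equation}
The next two lemmas provide the refinements that we need. Their conclusions are stated so as to survive all further refinement.

\begin{lemma}\label{step1}
Let $\cA_0\subseteq\cM$ be balanced, let $p\in\cA_0$ be a projection, let $F\subseteq\cM$ be finite, and let $\vp>0$. There are a balanced $\cA_1\supseteq\cA_0$ and a vector $\zeta\in pL^2(\cM)(1-p)$ such that
\begin{equation}
\dist\bigl(px(1-p),[\cA_1\zeta\cA_1]\bigr)<\vp,\qquad x\in F.
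\end{equation}
\end{lemma}

\begin{proof}
Write $p=\sum_{a\in\Sigma}e_{aa}$. Apply Corollary~\ref{local} to the set of all entries of the members of $F$, with $\vp/r$ in place of $\vp$, to obtain $\cB$, $\cC$ and $\eta$. In \eqref{refine}, take $\cD_a=\cB$ for $a\in\Sigma$ and $\cD_a=\cC$ for $a\notin\Sigma$. Put
\[
\zeta=\sum_{a\in\Sigma,\ b\notin\Sigma}e_{ab}\otimes\eta .
\]
Then $[\cA_1\zeta\cA_1]$ contains $e_{ab}\otimes[\cB\eta\cC]$ whenever $a\in\Sigma$ and $b\notin\Sigma$. The square of the distance in question is therefore less than $r^2\cdot r^{-1}(\vp/r)^2\le\vp^2$.
\end{proof}

\begin{lemma}\label{step2}
Let $\cA_0\subseteq\cM$ be balanced, let $F\subseteq\cM$ be finite, and let $\vp>0$. There are a balanced $\cA_1\supseteq\cA_0$ and a unitary $v\in\cA_1$ such that \eqref{wahp} holds for all $x,y\in F$ and every abelian von Neumann algebra $\cA$ with $\cA_1\subseteq\cA\subseteq\cM$.
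\end{lemma}

\begin{proof}
We may assume that $F$ consists of contractions. Put $\delta=\vp/7$. We first enlarge $\cA_0$ so that
\begin{equation}\label{diag}
\|\EE_{\cA_0'\cap\cM}(x)-\EE_{\cA_0}(x)\|_2<\delta,\qquad x\in F.
\end{equation}
Consider one self-adjoint $h\in\cM$. Each $h_{aa}$ lies in a diffuse abelian subalgebra of $\cN$, which is generated by an increasing sequence of balanced algebras of dimensions $2,4,8,\dots$. So we can choose \eqref{refine} such that $\EE_{\cA_0'\cap\cM}(h)=\sum_ae_{aa}\otimes h_{aa}$ is within $\delta/2$ of $\cA_1$. For any abelian $\cA\supseteq\cA_1$, applying $\EE_{\cA'\cap\cM}$ shows that $\EE_{\cA'\cap\cM}(h)$ is within $\delta/2$ of $\cA$. We obtain \eqref{diag} by doing this successively for the real and imaginary parts of the members of $F$.

Now take \eqref{blocks} for the enlarged $\cA_0$. Choose $q\ge2$ with $r(2/q)^{1/2}<\delta$, and apply Lemma~\ref{free}~(ii) to the entries of the members of $F$. Define $\cA_1$ by \eqref{refine}, and put $v=\sum_be_{bb}\otimes v_b$. Let $\cA\supseteq\cA_1$ be abelian, and write
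\[
\Delta(x,y)=\EE_\cA(xvy)-\EE_\cA(x)v\EE_\cA(y).
\]
This bilinear map vanishes if either variable lies in $\cA$, and
\[
\|\Delta(x,y)\|_2\le2\min\{\|x\|_2\|y\|,\ \|x\|\|y\|_2\}.
\]
For $x\in F$ let $x^\circ=x-\EE_{\cA_0'\cap\cM}(x)$ be its off-diagonal part. Then $\|x^\circ\|\le2$ and $\EE_\cA(x^\circ)=0$, while $x-x^\circ$ is within $\delta$ of $\cA_0$ by \eqref{diag}. Hence, for $x,y\in F$,
\begin{equation}\label{delta}
\|\Delta(x,y)\|_2\le6\delta+\|\EE_\cA(x^\circ vy^\circ)\|_2\le6\delta+\|\EE_{\cA_1'\cap\cM}(x^\circ vy^\circ)\|_2 .
\end{equation}
The operator in the last term is diagonal, and its $a$-th entry is
\[
\sum_{b\ne a}\sum_ffx_{ab}v_by_{ba}f,
\]
where $f$ runs over the minimal projections of $\cD_a$. By \eqref{cross}, this entry has $\|\cdot\|_2$-norm at most $r(2/q)^{1/2}<\delta$. So \eqref{delta} gives $\|\Delta(x,y)\|_2<\vp$.
\end{proof}

\begin{theorem}\label{main}
Every separable McDuff factor $\cM$ of type $\mathrm{II}_1$ contains a strongly singular masa $\cA$ for which $(\cA\cup J\cA J)''$ is maximal abelian in $B(L^2(\cM))$.
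\end{theorem}

\begin{proof}
Choose finite sets $F_1\subseteq F_2\subseteq\cdots$ in $\cM$ whose union meets each operator norm ball about $0$ of integer radius in a $\|\cdot\|_2$-dense subset. Put $\cA_1=\CC1$. Given a balanced $\cA_n$, apply Lemma~\ref{step1} successively to the finitely many projections of $\cA_n$, and then apply Lemma~\ref{step2}, always with $F=F_n$ and $\vp=1/n$. Call the resulting balanced algebra $\cA_{n+1}$, and let $\cA=(\bigcup_n\cA_n)''$.

By construction and density, $\cA$ satisfies the hypothesis of Lemma~\ref{rss}. It is therefore strongly singular and, being abelian, it is a masa. Let $p$ be a projection in $\bigcup_n\cA_n$. It belongs to $\cA_n$ for all large $n$, and the vectors $px(1-p)$, $x\in\bigcup_nF_n$, are dense in $pL^2(\cM)(1-p)$. So the restriction of $\cZ_\cA$ to this subspace satisfies the hypothesis of Lemma~\ref{cyclic}, and is maximal abelian. The result follows from Lemma~\ref{corners}.
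\end{proof}

\begin{corollary}
Let $\cM$ be a separable McDuff factor of type $\mathrm{II}_1$. Every nonempty subset of $\NN\cup\{\infty\}$ is the Puk\'anszky invariant of some masa in $\cM$.
\end{corollary}

\begin{proof}
White proved this for every separable McDuff factor which contains a masa with Puk\'anszky invariant $\{1\}$, \cite{White}. Theorem~\ref{main} supplies such a masa.
\end{proof}

\begin{example}
For every separable type $\mathrm{II}_1$ factor $\cN$, the factor $\cN\vt\cR$ has a simple masa. When $\cN=VN(\FF_n)$, $2\le n<\infty$, there is no simple masa in $\cN$, \cite{Ge,Dyk}, and no Cartan masa in $\cN\vt\cR$, \cite{OP}. Thus tensoring with $\cR$ can create a simple masa without creating a Cartan masa.\hfill$\square$
\end{example}

\section{Pairs of hyperfinite subfactors}

Popa conjectured in \cite{PopaTight} that a factor is tight, in the sense of \eqref{tightdef}, whenever all of its amplifications are singly generated. Separable McDuff factors satisfy this hypothesis, \cite{GP}. We now verify the conclusion for them. Only Proposition~\ref{transfer} is needed, because the left and right actions of $\MM_k$ generate $B(L^2(\MM_k))$. All matrix subalgebras below are unital.

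\begin{lemma}\label{step3}
Let $\cM$ be a separable McDuff factor, let $\cP_0,\cP_1\subseteq\cM$ be copies of $\MM_r$, let $F\subseteq L^2(\cM)$ be finite, and let $\vp>0$. There are copies $\cQ_i\supseteq\cP_i$ of $\MM_{rk}$ in $\cM$, for some $k\ge2$, and a finite dimensional subspace $G\subseteq L^2(\cM)$, with the following properties.
\begin{enumerate}
\item[(i)] $\dist(\xi,G)<\vp$ for all $\xi\in F$.
\item[(ii)] For each contraction $t\in B(G)$ there is a contraction $s\in(\cQ_0\cup J\cQ_1J)''$ with $\|s\xi-t\xi\|_2\le\vp\|\xi\|_2$ for all $\xi\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a unitary $u\in\cM$ with $\cP_1=u^*\cP_0u$. The unitary $\xi\mapsto\xi u^*$ on $L^2(\cM)$ commutes with left multiplication, and carries right multiplication by $u^*bu$ to right multiplication by $b$, for every $b\in\cM$. So we may assume that $\cP_0=\cP_1=\MM_r$. By \eqref{mcduff}, we can write $\cM=\MM_r\otimes\cN_0\vt\cR$ and choose a finite dimensional subspace $E\subseteq\cN_0$ such that $G=L^2(\MM_r)\otimes E\otimes1$ satisfies (i).

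Apply Proposition~\ref{transfer} to $E\subseteq\cN_0$, with $\vp/2$ in place of $\vp$, and embed $\MM_k$ in $\cR$. Put
\[
\cQ_0=\MM_r\otimes U^*(1\otimes\MM_k)U,\qquad \cQ_1=\MM_r\otimes V(1\otimes\MM_k)V^*.
\]
The unitary $\Phi\xi=U\xi V$ on $L^2(\cM)$ carries the left action of $\cQ_0$ and the right action of $\cQ_1$ to the left and right actions of $\MM_r\otimes\MM_k$. These generate $B(L^2(\MM_r))\otimes B(L^2(\MM_k))$, acting on the corresponding tensor factors of $L^2(\cM)$. For a contraction $t\in B(G)=B(L^2(\MM_r))\otimes B(E)$, the operator
\[
s=\Phi^*\,(\mathrm{id}\otimes\pi)(t)\,\Phi
\]
is therefore a contraction in $(\cQ_0\cup J\cQ_1J)''$. By \eqref{t1}, the restriction of $\Phi$ to $G$ is within $\vp/2$ of $1\otimes\Lambda$ in operator norm. By \eqref{t2}, we have $(\mathrm{id}\otimes\pi)(t)(1\otimes\Lambda)=(1\otimes\Lambda)t$. Hence
\[
\|s\xi-t\xi\|_2=\|(\mathrm{id}\otimes\pi)(t)\Phi\xi-\Phi t\xi\|_2\le\vp\|\xi\|_2,\qquad\xi\in G.\qedhere
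\]
\end{proof}

\begin{theorem}
Every separable McDuff factor $\cM$ of type $\mathrm{II}_1$ contains hyperfinite type $\mathrm{II}_1$ subfactors $\cR_0,\cR_1$ such that $(\cR_0\cup J\cR_1J)''=B(L^2(\cM))$.
\end{theorem}

\begin{proof}
Let $(\xi_n)$ be a dense sequence in $L^2(\cM)$. Starting from $\cP_0=\cP_1=\CC1$, apply Lemma~\ref{step3} repeatedly, with $F=\{\xi_1,\dots,\xi_n\}$ and $\vp=1/n$ at the $n$-th stage. The two strictly increasing sequences of matrix algebras generate hyperfinite type $\mathrm{II}_1$ subfactors $\cR_0$ and $\cR_1$. Let $p_n$ be the projection onto the subspace $G$ obtained at the $n$-th stage, so that $p_n\to1$ strongly. For each contraction $t\in B(L^2(\cM))$ there are contractions $s_n\in(\cR_0\cup J\cR_1J)''$ with
\[
\|s_np_n-p_ntp_n\|\le1/n .
\]
Then $s_n\to t$ strongly, and so $t\in(\cR_0\cup J\cR_1J)''$.
\end{proof}

\end{document}
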